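\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\numberwithin{equation}{section}

\title{A WEIGHTED EXTENSION OF DELSARTE'S METHOD.\\ THE OPTIMALITY OF KERDOCK CODES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

A finite subset $X$ of the unit sphere ${\bf S}^{n-1}\subset{\bf R}^n$ is a {\it spherical $s$-code} if $x\cdot y\leqslant s$ for all distinct $x,y\in X$. Let $M(n,s)$ be the largest size of such a code. The kissing number is $k(n)=M(n,1/2)$.

The vertices of the 24-cell can be written as the 16 points $(\pm\frac12,\pm\frac12,\pm\frac12,\pm\frac12)$ together with the 8 points $\pm e_i$. This arrangement has a relative in every dimension $n=4^r$. In 1972 Kerdock \cite{Ker} found binary codes of length $n$ with $n^2$ words and minimum distance $(n-\sqrt n)/2$ (see also \cite[Chap.~15]{MS}). Replace the bits by $\pm1/\sqrt n$ and add the $2n$ points $\pm e_i$. The result is a spherical code with
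$$n(n+2)\ \mbox{ points and }\ s=1/\sqrt n .$$
It consists of $n/2+1$ orthonormal bases and their negatives. These bases are {\it mutually unbiased}: vectors from different bases have scalar product $\pm1/\sqrt n$ \cite{CamS,CCKS}.

Is there a larger code with the same angle? For $r=1$ this is the kissing problem in four dimensions. For any $r$, a negative answer also shows that Kerdock's binary code is as large as its length and distance permit.

Among {\it antipodal} codes ($X=-X$) the answer has long been known. Delsarte, Goethals and Seidel \cite{DGS1} for scalar products $0,\pm s$, and Levenshtein \cite{Lev2} in general, proved that an antipodal $s$-code with $s^2<3/(n+2)$ has at most
\begin{equation}\label{B}
B(n,s)=\frac{2n(n+2)(1-s^2)}{3-(n+2)s^2}
\end{equation}
points. We have $B(n,1/\sqrt n)=n(n+2)$. For arbitrary codes, Levenshtein's form \cite{Lev3} of Delsarte's method \cite{DGS2,KL} gives only
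$$M(n,1/\sqrt n)\leqslant n^2+\tfrac12n^{3/2}+\tfrac32n .$$
For $n=4$ this is 26. Higher degrees give 25 \cite{OdS}, and Delsarte's method cannot do better there \cite{AB}.

Musin \cite{Mus1,Mus2} proved that $k(4)=24$ by an extension of this method. His polynomial may be positive near $-1$, and the harm is limited because few points of a code fit near the antipode of a given point. Pfender \cite{Pf} exploited the same region in another way. Later Bachoc and Vallentin \cite{BV} introduced semidefinite bounds based on triples of points. In 2024 Cohn, de Laat and Leijenhorst \cite{CLL} solved these programs exactly by computer for $n=16,64,256,1024$, and showed that $M(n,1/\sqrt n)=n(n+2)$ in these four dimensions. Each dimension needed its own computation. To our knowledge the problem has remained open for every $r\geqslant6$, for both spherical and binary codes.

In this paper we settle all the remaining cases. We prove that {\it for every $n\geqslant2500$ and $0<s\leqslant1/\sqrt n$ the antipodal bound \eqref{B} holds for all spherical $s$-codes, and only antipodal codes can attain it.} Together with the cases above this gives
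$$M(n,1/\sqrt n)=n(n+2)\quad\mbox{for all } n=4^r,$$
so $k(4)=24$ is the first of an infinite sequence of exact values. It also follows that all Kerdock binary codes are optimal.

From Musin we take the idea of treating the neighborhood of the antipode separately. The new step is to let the function depend on the points. Each point receives a weight that measures how far the code is from containing its antipode. Nearly antipodal points are then joined in pairs, and the terms of Delsarte's sum are estimated two or four at a time. The proof uses polynomials of degree at most four and needs no computer.

\section{Delsarte's method}

From now on
$$n\geqslant2500,\qquad 0<s\leqslant1/\sqrt n\leqslant1/50,$$
and $X\subset{\bf S}^{n-1}$ is a spherical $s$-code with $N$ points. Sums over $x,y$ run over all ordered pairs of points of $X$, including $x=y$.

The first Gegenbauer polynomials for ${\bf S}^{n-1}$, normalized to be monic, are $Q_0=1$, $Q_1=t$,
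$$Q_2=t^2-\frac1n,\quad Q_3=t^3-\frac{3t}{n+2},\quad Q_4=t^4-\frac{6t^2}{n+4}+\frac{3}{(n+2)(n+4)}.$$
Schoenberg's theorem \cite{Scho} states that
\begin{equation}\label{Sch}
\sum_{x,y}g_xg_y\,Q_j(x\cdot y)\geqslant0\quad\mbox{for all real numbers } g_x .
\end{equation}
Delsarte's method uses this with all $g_x=1$.

We need three polynomials:
\begin{align*}
K(t)&=t^4+2st^3-s^2t^2-4s^3t,\\
C(t)&=(t-s)(t+s)^2=t^3+st^2-s^2t-s^3,\\
E(t)&=s^2t^2+2s^3t-s^4 .
\end{align*}
Their expansions are
\begin{align*}
K&=Q_4+2sQ_3+\Bigl(\frac6{n+4}-s^2\Bigr)Q_2+2s\Bigl(\frac3{n+2}-2s^2\Bigr)Q_1+c_0,\\
C&=Q_3+sQ_2+\Bigl(\frac3{n+2}-s^2\Bigr)Q_1+s\Bigl(\frac1n-s^2\Bigr),\\
E&=s^2Q_2+2s^3Q_1+s^2\Bigl(\frac1n-s^2\Bigr),
\end{align*}
where
$$c_0=\frac{3-(n+2)s^2}{n(n+2)}=\frac{2(1-s^2)}{B(n,s)}.$$
Since $s^2\leqslant1/n$, all these coefficients are nonnegative, and the coefficient of $Q_2$ in $K$ is at least $3s^2$. Direct multiplication gives
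\begin{equation}\label{F}
K(t)+\bigl(\tfrac34-s\bigr)C(t)+E(t)=\bigl(t+\tfrac34\bigr)C(t).
\end{equation}

Let us regard points as column vectors and put
$$P=\sum_x\Bigl(xx^{T}-\frac1nI\Bigr).$$
In the Frobenius norm, $\|P\|^2=\sum_{x,y}Q_2(x\cdot y)$. Hence \eqref{Sch} yields
\begin{equation}\label{Del}
\sum_{x,y}K(x\cdot y)\geqslant c_0N^2+3s^2\|P\|^2 .
\end{equation}
If $X$ is antipodal, the odd part of $K$ cancels and
\begin{equation}\label{anti}
\sum_{x,y}K(x\cdot y)=2N(1-s^2)+\sum_{y\ne\pm x}(x\cdot y)^2\bigl((x\cdot y)^2-s^2\bigr).
\end{equation}
In this case every term of the last sum is nonpositive, so $N\leqslant B(n,s)$. This is the classical proof of \eqref{B}.

Note that $B(n,s)$ is strictly increasing in $s$. In particular $B(n,s)\leqslant n(n+2)$.

\section{A weighted extension of Delsarte's method}

For each $x\in X$,
\begin{equation}\label{one}
\mbox{there is at most one } y\in X \mbox{ with } x\cdot y<-\tfrac34 .
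\end{equation}
Indeed, two such points would be within the angle $\arccos\frac34$ of $-x$. Their scalar product would then exceed $2(\frac34)^2-1=\frac18>s$.

\medskip
\noindent{\bf Definition.} Points $x,x'\in X$ form a {\it pair} if $x\cdot x'\leqslant-1+s$. By \eqref{one}, different pairs are disjoint. A point that belongs to no pair is {\it single}, and $U$ is the set of single points. Put
$$w_x=w_{x'}=\frac{x+x'}2\ \mbox{ for a pair } \{x,x'\},\qquad w_x=0\ \mbox{ for } x\in U,$$
and $\varepsilon_x=\|w_x\|^2$. The {\it weight} $g_x\geqslant0$ is defined by
$$g_x^2=\max\bigl\{10\,\varepsilon_x,\ 28\min(\varepsilon_x,s^2)\bigr\}\ \mbox{ for } x\notin U,\qquad g_x^2=\tfrac34-s\ \mbox{ for } x\in U.$$

\medskip
For a pair we have $x\cdot x'=-1+2\varepsilon_x$ and $0\leqslant\varepsilon_x\leqslant s/2$. An exactly antipodal pair has weight zero.

Let
$$R(x,y)=3s^2\bigl((x\cdot w_y)^2+(y\cdot w_x)^2-(w_x\cdot w_y)^2\bigr).$$
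In place of Delsarte's polynomial we use the symmetric function
$$T(x,y)=K(x\cdot y)+g_xg_y\,C(x\cdot y)-R(x,y)+
\begin{cases}E(x\cdot y),& x,y\in U,\\ 0&\mbox{otherwise.}\end{cases}$$

The terms play the following roles. When a pair moves away from the antipodal position, $K(x\cdot x')$ drops by about $8\varepsilon_x$. About $6\varepsilon_x$ of this drop pays for the term $R$, and the rest pays for the weights. The weights are cheap because $C(1)$ and $C(x\cdot x')$ nearly cancel. In return, $-R$ and $g_xg_yC$ make the total interaction of a pair with any other pair, or with any single point, nonpositive.

\begin{lemma}\label{L1}
$\displaystyle\ \sum_{x,y}T(x,y)\geqslant c_0N^2-\frac{6s^2N}{n}\sum_x\varepsilon_x .$
\end{lemma}

\begin{lemma}\label{L2}
Let $\{x,x'\}$ be a pair.

\noindent $(i)$ If $y\in U$, then $T(x,y)+T(x',y)\leqslant0$.

\noindent $(ii)$ If $\{y,y'\}$ is another pair, then
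$$T(x,y)+T(x,y')+T(x',y)+T(x',y')\leqslant0.$$
\end{lemma}

\begin{lemma}\label{L3}
$(i)$ If $\{x,x'\}$ is a pair, then
$$T(x,x)+T(x,x')\leqslant2(1-s^2)-6.3\,\varepsilon_x.$$
$(ii)$ If $x\in U$, then $\sum_{y\in U}T(x,y)\leqslant2(1-s^2)-s/9$.
\end{lemma}

These lemmas are proved in Section 5.

\begin{theorem}\label{T1}
Let $n\geqslant2500$ and $0<s\leqslant1/\sqrt n$. Then every spherical $s$-code $X\subset{\bf S}^{n-1}$ satisfies
$$|X|\leqslant\frac{2n(n+2)(1-s^2)}{3-(n+2)s^2}.$$
If equality holds, then $X=-X$, $\ x\cdot y\in\{0,\pm s\}$ whenever $y\ne\pm x$, and $\sum_xxx^T=(|X|/n)I$.
\end{theorem}

\begin{proof}
Suppose first that $N\leqslant(n+1)^2$. Then $6s^2N/n\leqslant6(1+1/n)^2<6.01$. Divide $X$ into the pairs and the set $U$. By Lemma \ref{L2}, the terms $T(x,y)$ with $x$ and $y$ in different parts have a nonpositive sum. Lemma \ref{L3} bounds the other terms. With Lemma \ref{L1} we get
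$$c_0N^2-6.01\sum_x\varepsilon_x\leqslant\sum_{x,y}T(x,y)\leqslant2N(1-s^2)-6.3\sum_x\varepsilon_x-\frac s9|U| .$$
Since $2(1-s^2)=c_0B(n,s)$, this implies
\begin{equation}\label{main}
c_0N\bigl(B(n,s)-N\bigr)\geqslant\frac14\sum_x\varepsilon_x+\frac s9|U| .
\end{equation}
Thus $N\leqslant B(n,s)<(n+1)^2$. In particular, no $s$-code has exactly $(n+1)^2$ points. A subset of a code is a code, so none has more, and the bound holds for every $X$.

If $N=B(n,s)$, then \eqref{main} shows that $U$ is empty and all $\varepsilon_x$ vanish. So $X=-X$. Now compare \eqref{Del} with \eqref{anti}. Since $c_0N^2=2N(1-s^2)$, we must have $P=0$, and every term of the last sum in \eqref{anti} must vanish.
\end{proof}

\section{Two polynomial inequalities}

The proof of Lemma \ref{L2} rests on two inequalities that involve neither $n$ nor $s$. Put
$$p(\xi)=\xi^4+2\xi^3-\xi^2-4\xi,\qquad q(\xi)=(\xi-1)(\xi+1)^2,\qquad p_H=p+Hq,$$
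where $H\geqslant0$. Then $K(s\xi)=s^4p(\xi)$ and $C(s\xi)=s^3q(\xi)$. We have
\begin{equation}\label{pH}
p_H(\xi)=2-(\xi+1)^2\bigl(2-\xi^2+H(1-\xi)\bigr).
\end{equation}
In particular $p_H(1)=-2$, and
\begin{equation}\label{par}
p_H(\xi)\leqslant2-(1+\xi)^2\quad\mbox{for } -1\leqslant\xi\leqslant1 .
\end{equation}
For $\xi\leqslant1$ we have $q(\xi)\leqslant0$, so $p_H(\xi)$ is nonincreasing in $H$.

\begin{lemma}\label{L4}
Let $\xi_1,\xi_2\leqslant1$ and $\delta=(\xi_1+\xi_2)/2$. Suppose that $H\geqslant2|\delta|$ and $H\geqslant\frac92\min(|\delta|,1)$. Then
$$p_H(\xi_1)+p_H(\xi_2)\leqslant6\delta^2 .$$
\end{lemma}

\begin{proof}
Write the two numbers as $\delta\pm a$, where $0\leqslant a\leqslant1-\delta$. The left side is a quadratic polynomial in $a^2$ with positive leading coefficient. So it is enough to consider $a=0$ and $a=1-\delta$.

\medskip
{\bf 1.} Let $0\leqslant\delta\leqslant1$. For $a=0$ we have
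$$p_H(\delta)\leqslant\delta(\delta^3+2\delta^2-\delta-4)\leqslant0.$$
For $a=1-\delta$, \eqref{par} gives $p_H(1)+p_H(2\delta-1)\leqslant0$.

\medskip
{\bf 2.} Let $\delta=-\lambda<0$ and $a=1+\lambda$. By \eqref{pH},
$$p_H(1)+p_H(-1-2\lambda)=-4\lambda^2\bigl(1+(H-2\lambda)(2+2\lambda)\bigr)\leqslant0 .$$

{\bf 3.} Let $\delta=-\lambda<0$ and $a=0$. We have to show that
$$p_H(-\lambda)-3\lambda^2=\lambda(\lambda^3-2\lambda^2-4\lambda+4)-H(1+\lambda)(1-\lambda)^2$$
is nonpositive. If $\lambda\geqslant1$, we use $H\geqslant2\lambda$ and get the upper bound $-\lambda(\lambda^3+2\lambda-2)<0$. If $\lambda\leqslant1$, we use $H\geqslant\frac92\lambda$ and get the upper bound
$$-\frac\lambda2\bigl(7\lambda^3-5\lambda^2-\lambda+1\bigr)=-\frac\lambda2\Bigl((7\lambda+3)\bigl(\lambda-\tfrac47\bigr)^2+\frac{7\lambda+1}{49}\Bigr)<0 .\qedhere$$
\end{proof}

\begin{lemma}\label{L5}
Let $m_i+|\beta_i|\leqslant1$ for $i=1,2$, and let $\delta=(m_1+m_2)/2$. Suppose that $|\delta|\leqslant\frac12$ and $H\geqslant10|\delta|$. Then
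$$\sum_{i=1}^2\bigl(p_H(m_i+\beta_i)+p_H(m_i-\beta_i)\bigr)\leqslant6(\beta_1^2+\beta_2^2)+12\delta^2 .$$
\end{lemma}

\begin{proof}
{\bf 1.} We may assume that $H=10|\delta|$ and $\beta_i\geqslant0$. Put
\begin{align*}
\psi(m,\beta)&=\tfrac12\bigl(p_H(m+\beta)+p_H(m-\beta)\bigr)-3\beta^2\\
&=p_H(m)+\beta^2\bigl(6m^2+6m-4+H(3m+1)\bigr)+\beta^4 .
\end{align*}
The claim is that $\psi(m_1,\beta_1)+\psi(m_2,\beta_2)\leqslant6\delta^2$. Since $\psi$ is convex in $\beta^2$, it is enough to consider $\beta_i\in\{0,1-m_i\}$. The case $\beta_1=\beta_2=0$ is Lemma \ref{L4}.

Let $\Psi(m)=\psi(m,1-m)$. The two expressions for $\psi$ give the identities
\begin{align}
\Psi(m)&=(1-m)^2-2-2(1-m^2)(2m-1)^2-4Hm^2(1-m),\label{Psi1}\\
\Psi(m)&=p_H(m)+(1-m)^2J(m),\label{Psi2}
\end{align}
where $J(m)=7m^2+4m-3+H(3m+1)$.

\medskip
{\bf 2.} Let $\delta\geqslant0$. Then $m_1,m_2\in[-1,1]$. On this interval \eqref{Psi1} implies
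$$\Psi(m)\leqslant(1-m)^2-2\leqslant2-(1+m)^2 .$$
By symmetry we may assume that $\beta_1=1-m_1$. The last inequalities and \eqref{par} show that, for either value of $\beta_2$,
$$\psi(m_1,\beta_1)+\psi(m_2,\beta_2)\leqslant(1-m_1)^2-(1+m_2)^2 .$$
This is nonpositive because $1+m_2\geqslant1-m_1\geqslant0$.

\medskip
{\bf 3.} Let $\delta=-\lambda<0$, so that $H=10\lambda$. We may assume that $m_1\geqslant m_2$. Then
$$-\tfrac12\leqslant-\lambda\leqslant m_1\leqslant1,\qquad -1-2\lambda\leqslant m_2\leqslant-\lambda .$$
The function $J$ is convex, and
$$J(-1-2\lambda)=-32\lambda^2<0,\qquad J(-\lambda)=-23\lambda^2+6\lambda-3<0 .$$
Hence $\Psi(m_2)\leqslant p_H(m_2)$ by \eqref{Psi2}, and we may take $\beta_2=0$. It remains to prove that $\Psi(m_1)+p_H(m_2)\leqslant6\lambda^2$.

\medskip
{\bf 4.} Put $\eta=1-m_1$ and $\rho=1+m_2=\eta-2\lambda$. The concave function $1-m^2-Hm$ is positive at $m=0$ and at $m=-1-2\lambda$, so it is positive at $m_2$. Therefore \eqref{pH} and \eqref{Psi1} give
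$$p_H(m_2)\leqslant2-(1+10\lambda)\rho^2,\qquad \Psi(m_1)\leqslant\eta^2-2-40\lambda m_1^2\eta .$$
Adding these inequalities, we obtain
$$\Psi(m_1)+p_H(m_2)-6\lambda^2\leqslant\lambda\bigl(4\eta-10\lambda-10\rho^2-40m_1^2\eta\bigr).$$
If $m_1\geqslant\frac13$, then $40m_1^2\eta\geqslant4\eta$. If $m_1<\frac13$, then $\eta>\frac23$ and
$$10\lambda+10\rho^2=5\eta-5\rho+10\rho^2\geqslant5\eta-\tfrac58>4\eta .$$
In both cases the right side is nonpositive.
\end{proof}

\section{Proofs of Lemmas 1--3}

\begin{proof}[Proof of Lemma \ref{L1}]
By \eqref{Sch} and the expansions of $C$ and $E$,
$$\sum_{x,y}g_xg_y\,C(x\cdot y)\geqslant0,\qquad\sum_{x,y\in U}E(x\cdot y)\geqslant0 .$$
Let $W=\sum_yw_yw_y^T$. From $\|P-W\|^2\geqslant0$ we get
$$\|P\|^2\geqslant2\,{\rm tr}(PW)-\|W\|^2=2\sum_{x,y}(x\cdot w_y)^2-\frac{2N}n\sum_y\varepsilon_y-\sum_{x,y}(w_x\cdot w_y)^2 .$$
In other words,
$$3s^2\|P\|^2\geqslant\sum_{x,y}R(x,y)-\frac{6s^2N}n\sum_x\varepsilon_x .$$
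Now the lemma follows from \eqref{Del}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L2}]
Write $x=w_x+u$ and $x'=w_x-u$. In both parts let $H=g_xg_y/s$. The two points of a pair have the same weight, so each term has the form
$$T(x,y)=s^4\,p_H(x\cdot y/s)-R(x,y)$$
with the same $H$.

\medskip
$(i)$ The numbers $\xi_1=x\cdot y/s$ and $\xi_2=x'\cdot y/s$ are at most 1. Their mean is $\delta=y\cdot w_x/s$, so $\delta^2\leqslant\varepsilon_x/s^2$. Since $w_y=0$, we have $R(x,y)=R(x',y)=3s^4\delta^2$. Also $g_y^2\geqslant0.73$, and therefore
$$H^2\geqslant7.3\,\delta^2\geqslant4\delta^2,\qquad H^2\geqslant20.44\min(\delta^2,1)\geqslant\tfrac{81}4\min(\delta^2,1).$$
By Lemma \ref{L4},
$$T(x,y)+T(x',y)=s^4\bigl(p_H(\xi_1)+p_H(\xi_2)-6\delta^2\bigr)\leqslant0 .$$

$(ii)$ Write $y=w_y+v$ and $y'=w_y-v$, and put
$$a=\frac{u\cdot v}s,\qquad b=\frac{u\cdot w_y}s,\qquad c=\frac{w_x\cdot v}s,\qquad \delta=\frac{w_x\cdot w_y}s .$$
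The four scalar products between the two pairs, divided by $s$, are
$$(\delta+a)\pm(b+c),\qquad(\delta-a)\pm(b-c).$$
All of them are at most 1. Let $m_1=\delta+a$, $\beta_1=b+c$, $m_2=\delta-a$, $\beta_2=b-c$. We have
$$|\delta|\leqslant\frac{\sqrt{\varepsilon_x\varepsilon_y}}s\leqslant\frac12,\qquad H\geqslant\frac{10\sqrt{\varepsilon_x\varepsilon_y}}s\geqslant10|\delta| .$$
The scalar products of $x,x'$ with $w_y$ are $s(\delta\pm b)$, and those of $y,y'$ with $w_x$ are $s(\delta\pm c)$. So the four values of $R$ add up to
$$12s^4(b^2+c^2+\delta^2)=s^4\bigl(6(\beta_1^2+\beta_2^2)+12\delta^2\bigr).$$
Thus the required inequality is exactly Lemma \ref{L5}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L3}]
$(i)$ Let $\varepsilon=\varepsilon_x\leqslant s/2$ and $\tau=1-2\varepsilon=-x\cdot x'$. Since $x\cdot w_x=x'\cdot w_x=\varepsilon$, we have $R(x,x)=R(x,x')=3s^2\varepsilon^2\geqslant0$. Next,
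$$\tau^4\leqslant1-8\varepsilon+24\varepsilon^2,\qquad1-\tau^3\leqslant6\varepsilon,\qquad1-\tau^2\leqslant4\varepsilon .$$
It follows that
\begin{align*}
K(1)+K(-\tau)&=1+\tau^4+2s(1-\tau^3)-s^2(1+\tau^2)-4s^3(1-\tau)\\
&\leqslant2(1-s^2)+\varepsilon\,(-8+24s+4s^2),\\
C(1)+C(-\tau)&=1-\tau^3+s(1+\tau^2)-s^2(1-\tau)-2s^3\leqslant2s+6\varepsilon .
\end{align*}
For the two expressions in the definition of $g_x^2$ we have
$$10\varepsilon(2s+6\varepsilon)\leqslant50s\varepsilon,\qquad28\min(\varepsilon,s^2)(2s+6\varepsilon)\leqslant28\varepsilon(2s+6s^2)\leqslant60s\varepsilon .$$
Therefore
$$T(x,x)+T(x,x')\leqslant2(1-s^2)+\varepsilon\,(-8+84s+4s^2).$$
For $s\leqslant1/50$ the last bracket is less than $-6.3$.

\medskip
$(ii)$ If $x,y\in U$, then $R(x,y)=0$, and \eqref{F} gives $T(x,y)=F(x\cdot y)$, where
$$F(t)=\bigl(t+\tfrac34\bigr)(t-s)(t+s)^2 .$$
This polynomial is nonpositive on $[-\frac34,s]$. By \eqref{one}, at most one $y\ne x$ gives a positive term. For such a point, $x\cdot y=-\tau$ with $\frac34<\tau<1-s$, because $x$ is single. We have $\tau^2-s^2\leqslant(1-s^2)\tau^2$ and $\tau-s\leqslant(1-s)\tau$. Hence
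$$F(-\tau)=(\tau^2-s^2)(\tau-s)\bigl(\tau-\tfrac34\bigr)\leqslant(1-s^2)(1-s)^4\bigl(\tfrac14-s\bigr).$$
Also $F(1)=\frac74(1-s^2)(1+s)$ and $(1-s)^4\leqslant1-4s+6s^2$. Thus
$$\sum_{y\in U}T(x,y)\leqslant(1-s^2)\Bigl(2-\frac s4+\frac{11}2s^2\Bigr)\leqslant(1-s^2)\Bigl(2-\frac s8\Bigr)\leqslant2(1-s^2)-\frac s9 .\qedhere$$
\end{proof}

\section{$M(n,1/\sqrt n)=n(n+2)$ for $n=4^r$}

\begin{theorem}\label{T2}
Let $n\geqslant2500$. Then a spherical $1/\sqrt n$-code in ${\bf S}^{n-1}$ has at most $n(n+2)$ points. It has exactly $n(n+2)$ points if and only if it consists of $n/2+1$ mutually unbiased orthonormal bases and their negatives.
\end{theorem}

\begin{proof}
The bound is Theorem \ref{T1} with $s=1/\sqrt n$, and such a system of bases clearly attains it. Conversely, suppose that $|X|=n(n+2)$. By Theorem \ref{T1}, $X$ is antipodal with scalar products $0,\pm1/\sqrt n,\pm1$. For such codes the conclusion is known (see \cite{CCKS}), and we include a short argument.

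For each $x\in X$ we have $\sum_y(x\cdot y)^2=n+2$. So $x$ has scalar product $\pm1/\sqrt n$ with exactly $n^2$ points, and is orthogonal to $2n-2$ points. Consider the graph on the $n(n+2)/2$ lines spanned by points of $X$, where two lines are adjacent if they are orthogonal. It is regular of degree $n-1$.

Assign to the line through $x$ the matrix $xx^T-I/n$. The Gram matrix of these matrices has entries $(x\cdot y)^2-1/n$, so it is $1/n$ times the Laplacian of the graph. Its rank is at most $n(n+1)/2-1$, the dimension of the space of symmetric matrices with zero trace. Hence the graph has at least $n/2+1$ components. Each component has at least $n$ vertices. Therefore there are exactly $n/2+1$ components, and each is a complete graph on $n$ vertices. These components give the required bases.
\end{proof}

Let $A(n,d)$ be the largest size of a binary code of length $n$ and minimum distance at least $d$. A {\it Hadamard code} consists of the rows of a Hadamard matrix and their negatives, read as binary words.

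\begin{theorem}\label{T3}
If $n\geqslant2500$ and $d\geqslant(n-\sqrt n)/2$, then $A(n,d)\leqslant n^2$. A code attaining this bound is a union of $n/2$ Hadamard codes, and words from different Hadamard codes are at distance $(n\pm\sqrt n)/2$.
\end{theorem}

\begin{proof}
Send a word $(b_1,\ldots,b_n)$ to the point $((-1)^{b_1},\ldots,(-1)^{b_n})/\sqrt n$. Words at distance $\ell$ go to points with scalar product $1-2\ell/n$. For $\ell\geqslant d$ this is at most $1/\sqrt n$. After we add the $2n$ points $\pm e_i$, we still have a spherical $1/\sqrt n$-code. By Theorem \ref{T2}, the number of words is at most $n(n+2)-2n=n^2$.

In the case of equality the vectors $e_i$ give one of the $n/2+1$ bases. Each of the other bases gives a Hadamard code, and the distances follow from unbiasedness.
\end{proof}

Denote by $\varphi_n(N)$ the largest possible angular separation of $N$ points on ${\bf S}^{n-1}$.

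\begin{cor}\label{C1}
Let $n=4^r$ with $r\geqslant6$. Then
$$M\Bigl(n,\frac1{\sqrt n}\Bigr)=n(n+2),\qquad\varphi_n\bigl(n(n+2)\bigr)=\arccos\frac1{\sqrt n},$$
and
$$A\Bigl(n,\frac{n-\sqrt n}2\Bigr)=n^2 .$$
\end{cor}

\begin{proof}
The lower bounds come from Kerdock's code. The upper bounds on $M$ and $A$ are Theorems \ref{T2} and \ref{T3}. For $0<s<1/\sqrt n$ we have $B(n,s)<n(n+2)$, so Theorem \ref{T1} gives the upper bound on $\varphi_n$.
\end{proof}

The equality $M(n,1/\sqrt n)=n(n+2)$ is Musin's theorem \cite{Mus2} for $r=1$, and it is proved in \cite{CLL} for $2\leqslant r\leqslant5$. As in Theorem \ref{T3}, it implies the equality for $A$. So both hold for every $r\geqslant1$, and {\it every Kerdock code is optimal}.

\section{Concluding remarks}

Inequality \eqref{main} also describes codes that are nearly optimal. Let $s=1/\sqrt n$ and $|X|=n(n+2)-j$. Then $c_0N<2$, so
$$|U|\leqslant18j\sqrt n,\qquad\sum_x\varepsilon_x\leqslant8j .$$
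Thus a code whose size is within $o(n^{3/2})$ of $n(n+2)$ consists almost entirely of nearly antipodal pairs.

Theorem \ref{T1} is of interest on the interval $1/\sqrt{n+2}\leqslant s\leqslant1/\sqrt n$. At the left end it gives $n(n+1)$, the size of a tight spherical 5-design, and there Delsarte's method already suffices. At the right end it gives the Kerdock codes. The condition $s\leqslant1/\sqrt n$ is essential for our proof, since beyond this point the constant term in the Gegenbauer expansion of $C$ is negative.

The number 2500 comes from the estimates in Lemma \ref{L3}, and we have not tried to minimize it. Our argument does not reach $n\leqslant1024$. In these dimensions the statements about Kerdock codes rest on the computer-assisted proofs cited above. In particular, we obtain no new value of $k(n)$. It would be interesting to know whether $M(n,1/\sqrt n)\leqslant n(n+2)$ for every $n\geqslant2$.

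For $n=16$ the spherical Kerdock code is even universally optimal \cite{CLL}, that is, it minimizes the energy for every completely monotonic function of the squared distance. We do not know whether this is true for large $n$. Lemmas \ref{L4} and \ref{L5} use the hard constraint $x\cdot y\leqslant s$, so this question needs a further idea.

\end{document}
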